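# Optimal regularity of two-phase and constrained Bernoulli free boundaries for almost-minimizers in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study almost-minimizers, with error $r^{d+\alpha}$, of the two-phase and the constrained one-phase Bernoulli functionals with $C^{0,\beta}$ coefficients. In every dimension, near every contact point, including branch points, the free boundaries are $C^{1,\gamma}$ with $\gamma=\min\{\alpha/2,\beta,1/2\}$. The only exception is $\min\{\alpha/2,\beta\}=1/2$, where every $\gamma<1/2$ is allowed. This is optimal for every pair $(\alpha,\beta)$. In particular, minimizers of the two-phase problem have $C^{1,1/2}$ free boundaries at branch points, and so do the optimal cells of the multiphase eigenvalue problem.

## 1. Introduction

Let $d\ge2$. On an open subset of $\mathbb R^d$, let $A$ be a symmetric, uniformly elliptic matrix field and let $Q_1,Q_2$ be positive functions, all of class $C^{0,\beta}$ with $0<\beta\le1$. Set
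$$J(v,B)=\int_B A\nabla v\cdot\nabla v+Q_1\mathbf 1_{\{v>0\}}+Q_2\mathbf 1_{\{v<0\}}.$$
We treat two problems together.

* **(TP), two phases.** Every $v\in H^1_{loc}$ is admissible. The phases of $u$ are $u_1=u^+$ and $u_2=u^-$.
* **(W), one phase and a wall.** Admissible functions are nonnegative and vanish on $\{x_d\le0\}$. The only phase is $u_1=u$.

The index $i$ runs over the phases. Write $\Omega_i=\{u_i>0\}$, $\Gamma_i=\partial\Omega_i$, $s_1=1$ and $s_2=-1$. The *contact set* $\mathcal C$ is $\Gamma_1\cap\Gamma_2$ in (TP) and $\Gamma_1\cap\{x_d=0\}$ in (W).

An admissible $u$ is an *$\alpha$-almost-minimizer* if, for some constant $\Lambda$,
$$J(u,B_r(x))\le J(v,B_r(x))+\Lambda r^{d+\alpha}\tag{1}$$
for all small balls and all admissible $v$ equal to $u$ outside $B_r(x)$. For Lipschitz $u$, the multiplicative inequality used in [STV] implies (1).

Put $m_i(x,\xi)=A(x)\xi\cdot\xi-Q_i(x)$. With $m_i=m_i(x,\nabla u_i(x))$, the free boundary conditions are
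$$m_i\ge0\ \text{ on }\Gamma_i,\qquad m_i=0\ \text{ on }\Gamma_i\setminus\mathcal C,\qquad m_1=m_2\ \text{ on }\mathcal C\ \text{ in (TP)}.\tag{FB}$$

### Previous results

* Spolaor, Trey and Velichkov [STV] proved $C^{1,\eta}$ regularity, for some $\eta>0$, for Lipschitz almost-minimizers of (W) and (TP) when $d=2$. In (TP) they also assume that each phase solves a PDE.
* De Philippis, Spolaor and Velichkov [DSV] proved $C^{1,\eta}$ regularity near $\mathcal C$, for some $\eta>0$, in every dimension. They treat exact minimizers of (TP) with constant coefficients, and the shape problem (2) below. They mention another group's project on almost-minimizers; I am not aware that it has appeared.
* Chang-Lara and Savin [CS] proved $C^{1,1/2}$ regularity for exact solutions of the wall problem. Ferreri and Velichkov [FV] did so for a different, one-sided two-phase problem.
* For almost-minimizers, regularity at flat interior one-phase points is proved in [DET, DSS]. For two phases, [DET] proves uniform rectifiability and [DEST] proves local Lipschitz continuity with Hölder coefficients.
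* For exact planar solutions with constant coefficients, finer results on branch points are in [DSV2, FSV].

### New results

**Theorem 1.** *Let $u$ be a locally Lipschitz $\alpha$-almost-minimizer of (TP) or (W), and let $\sigma=\min\{\alpha/2,\beta\}$. Let*
$$0<\gamma\le\min\{\sigma,\tfrac12\},\qquad(\gamma,\sigma)\ne(\tfrac12,\tfrac12).$$
*Then near every $x_*\in\mathcal C$, in suitable orthonormal coordinates, $\Omega_i=\{s_ix_d>g_i(x')\}$ with $g_i\in C^{1,\gamma}$. Moreover $u_i\in C^{1,\gamma}(\overline{\Omega_i})$ there, and (FB) holds pointwise.*

*If $x_*\in\Gamma_i\setminus\mathcal C$ and some blow-up of $u_i$ at $x_*$ has the form $(p\cdot y)^+$, the same holds for the phase $i$ and every $\gamma\le\sigma$ with $\gamma<1$.*

In (TP) the Lipschitz assumption is automatic by [DEST]. In (W) we assume it, as [STV] does. The blow-up assumption at one-phase points always holds for $d\le4$ [JS], and for $d\le6$ according to the preprint [OAI].

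**Theorem 2.** *The following hold in both (TP) and (W), for every $d\ge2$.*

*(a) For every $(\alpha,\beta)$, the range of $\gamma$ at contact points cannot be enlarged. In particular, exact minimizers with constant coefficients need not be better than $C^{1,1/2}$, and $C^{1,1/2}$ can fail when $\sigma=1/2$.*

*(b) Let $A=I$, let the $Q_i$ be constant, and let $0<\alpha<1$. A Lipschitz admissible function is an $\alpha$-almost-minimizer near a contact point if and only if it satisfies the conclusion of Theorem 1 with $\gamma=\alpha/2$.*

**Corollary 3.** *Let $\mathcal D\subset\mathbb R^d$ be a bounded $C^{1,\beta}$ domain with $\beta>1/2$. Let $n\ge2$ and $q_i>0$, and let $(\Omega_1,\dots,\Omega_n)$ solve*
$$\min\Big\{\sum_i\big(\lambda_1(\Omega_i)+q_i|\Omega_i|\big):\ \Omega_i\subset\mathcal D\text{ open and disjoint}\Big\}.\tag{2}$$
*Then each $\partial\Omega_i$ is $C^{1,1/2}$ outside the interior one-phase singular set of [DSV], which is empty for $d\le4$. This includes all contact points with the other cells and with $\partial\mathcal D$.*

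To my knowledge, three things are new:

1. $C^1$ regularity at branch points of almost-minimizers when $d\ge3$.
2. The optimal exponents, and the characterization in Theorem 2(b).
3. The exponent $1/2$ at two-phase points when $d\ge3$, even for exact minimizers and for (2).

### Method

Almost-minimizers solve no equation. We show that $u_i\pm Ku_i^{1+\sigma}$ nevertheless satisfy exact mean value inequalities. This allows pointwise comparison arguments with no loss in the exponent.

We then use De Silva's improvement-of-flatness scheme [DS], with the linearized problems found in [CS, DSV]. A logarithmic barrier replaces the partial Harnack inequality. As in Andersson's work on the Signorini problem [A], we first obtain all exponents below $1/2$. The endpoint then follows from a discrete three-spheres argument.

## 2. Mean value inequalities and boundary conditions

Fix $x_*$ and discard any phase whose boundary does not contain it. All points lie in a small neighbourhood of $x_*$ and all radii are small. The constants $c,C$ do not depend on these points and radii.

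Multiplying $J$ and $u$ by constants, we assume $A\le I$ and $Q_i\ge1$. If $\sigma=1$ we decrease it slightly. The proof of Theorem 1 uses only the following three properties.

* **(H1)** $u$ is Lipschitz, and $A,Q_i\in C^{0,\sigma}$ with $0<\sigma<1$.
* **(H2)** Inequality (1) holds with error $\omega(r)r^d$, where $\omega(0+)=0$, for $x\in\Gamma_i$ and Lipschitz competitors.
* **(H3)** For all $x$, $r$ and $\zeta\in H_0^1(\Omega_i\cap B_r(x))$,
$$\Big|\int A(x)\nabla u_i(y)\cdot\nabla\zeta(y)\,dy\Big|\le Cr^{d/2+\sigma}\|\nabla\zeta\|_{L^2}.$$

To derive (H3) from (1), replace $u_i$ in $\Omega_i\cap B_r(x)$ by the solution $h\ge0$ of $\operatorname{div}(A\nabla h)=0$ with the same boundary values. The measure terms do not increase, so $\|\nabla(u_i-h)\|_{L^2}^2\le Cr^{d+\alpha}$. Freezing $A$ at $x$ costs $Cr^{d/2+\beta}\|\nabla\zeta\|_{L^2}$, and (H3) follows.

Property (H3) also follows from (H1) and Poincaré's inequality whenever $\operatorname{div}(A\nabla u_i)$ is bounded in $\Omega_i$. So (H1)–(H3) also cover the hypotheses of the two-phase theorem of [STV].

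For $x\in\Omega_i$ put $\delta(x)=\operatorname{dist}(x,\Gamma_i)$ and $E_r(x)=x+A(x)^{1/2}B_r$. Let $E(x)$ be the largest of these ellipsoids contained in $\Omega_i$. Its axes are comparable to $\delta(x)$. We write $\langle f\rangle_E$ for the average of $f$ over $E$.

**Lemma 4.** *There is $K>0$ such that, with $\Phi_\pm(t)=t\pm Kt^{1+\sigma}$:*

*(a) $|\langle u_i\rangle_{E_r(x)}-u_i(x)|\le C\delta(x)^{1+\sigma}$ whenever $E_r(x)\subset\Omega_i$.*

*(b) $\langle\Phi_+(u_i)\rangle_{E(x)}\ge\Phi_+(u_i(x))$ and $\langle\Phi_-(u_i)\rangle_{E(x)}\le\Phi_-(u_i(x))$ for $x\in\Omega_i$.*

*(c) If $x\in\overline{\Omega_i}$, then $B_r(x)$ contains a ball of radius $cr$ on which $u_i\ge cr$.*

*Proof.* (a) Test (H3) with $\zeta(y)=(r^2-|A(x)^{-1/2}(y-x)|^2)^+$. This gives
$$\Big|\frac d{dr}\langle u_i\rangle_{E_r(x)}\Big|=\frac1r\big|\langle\nabla u_i\cdot(y-x)\rangle_{E_r(x)}\big|\le Cr^\sigma,$$
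and we integrate in $r$.

(b) Write $\delta=\delta(x)$ and $E=E(x)$. Take $B_\rho(x)\subset E$ with $\rho=c\delta$, and a cutoff $\chi$ supported in this ball and equal to $1$ on $B_{\rho/2}(x)$.

Suppose $u_i\le\eta\rho$ on $B_\rho(x)$, with $\eta\le1$. Replacing $u_i$ by $(u_i-\eta\rho\chi)^+$ raises the Dirichlet term by at most $C\eta\rho^d$ and lowers the measure term by at least $c\rho^d$. By (H2), applied in a ball of radius $2\delta$ centred on $\Gamma_i$, we get $\eta\ge c$.

Thus $\sup_Eu_i\ge c\delta$. Since $u_i$ is Lipschitz and vanishes somewhere on $\partial E$,
$$\langle|u_i-u_i(x)|\rangle_E\ge c\delta.\tag{3}$$
On $E$ we have $0<u_i\le C\delta$, and on this range $(t^{1+\sigma})''\ge c\delta^{\sigma-1}$. Taylor's formula, (a) and (3) give
$$\langle u_i^{1+\sigma}\rangle_E-u_i(x)^{1+\sigma}\ge c\delta^{1+\sigma}-C\delta^{1+2\sigma}\ge c'\delta^{1+\sigma}.$$
Together with (a), this proves (b) for large $K$.

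(c) We use Caffarelli's chain argument. By continuity we may assume $x_0=x\in\Omega_i$. By (a) and (3) we can choose successively $x_{j+1}\in E(x_j)$ with $u_i(x_{j+1})-u_i(x_j)\ge c\delta(x_j)$. This increment dominates both $cu_i(x_j)$ and $c|x_{j+1}-x_j|$.

The values grow geometrically, so the chain leaves $B_{r/2}(x)$. If $x_{j+1}$ is the first point outside, then $cr\le u_i(x_{j+1})\le C\delta(x_j)$. Also $u_i(x_j)\ge c\delta(x_j)$, by (a), the Lipschitz bound and $\sup_{E(x_j)}u_i\ge c\delta(x_j)$. Hence $u_i(x_j)\ge cr$, and the Lipschitz bound gives the ball. ∎

A *model at $x$* is:

* for $x\in\mathcal C$ in (TP), a pair $p_1,p_2$ of vectors with opposite directions and $m_1(x,p_1)=m_2(x,p_2)\ge0$;
* for $x\in\mathcal C$ in (W), a positive multiple $p_1$ of $e_d$ with $m_1(x,p_1)\ge0$;
* for $x\in\Gamma_i\setminus\mathcal C$, a single vector $p_i$ with $m_i(x,p_i)\ge0$.

We say that $u$ is *$\varepsilon$-flat in $B_r(x)$ with model $p$* if, for each phase in the model,
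$$|u_i(y)-p_i\cdot(y-x)|\le\varepsilon r\quad\text{on }\overline{\Omega_i}\cap B_r(x).$$
By Lemma 4(c), this forces $|p_i|\le C$ when $\varepsilon\le1$.

A vector $\xi\ne0$ is an *upper slope* of $u_i$ at $x\in\Gamma_i$ if $u_i(x+y)\le(\xi\cdot y)^++o(|y|)$. It is a *lower slope* if $u_i(x+y)\ge(\xi\cdot y)^+-o(|y|)$.

**Lemma 5.** *If $x_*$ is as in Theorem 1, then for every $\varepsilon>0$ the function $u$ is $\varepsilon$-flat in arbitrarily small balls centred at $x_*$. Moreover, at every $x\in\Gamma_i$:*

* *(V1) An upper slope satisfies $m_i(x,\xi)\ge0$.*
* *(V2) If $x\notin\mathcal C$, a lower slope satisfies $m_i(x,\xi)\le0$.*
* *(V3) If $x\in\mathcal C$ in (TP), $\xi_i$ is a lower slope of $u_i$, and $\xi_j$ is an upper slope of the other phase, then $m_i(x,\xi_i)\le m_j(x,\xi_j)$.*

*Proof.* After a linear change of variables, $A(x)=I$. Let $U$ be a locally uniform limit of $u^k=u(x+r_k\,\cdot)/r_k$, with $r_k\to0$.

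The function $U$ minimizes the frozen functional among admissible Lipschitz competitors; the wall survives only if $x\in\mathcal C$. Indeed, given $V=U$ outside $B_R$, use $V+(1-\chi)(u^k-U)$ in (H2), where $\chi=1$ on $B_R$ and $\chi=0$ outside $B_{R+\eta}$. The annulus contributes at most $C\eta+o(1)$, and the functional is lower semicontinuous.

Weiss's monotonicity formula [W] uses only comparison with homogeneous extensions, so blow-ups of $U$ at $0$ are 1-homogeneous. They are also blow-ups of $u$. We may therefore take $U$ homogeneous. Each $U_j$ is harmonic where positive, and $U_j\not\equiv0$ if $x\in\Gamma_j$, by Lemma 4(c).

We use the following argument from [DSV]. Let $f,g\ge0$ be nonzero, Lipschitz, 1-homogeneous and harmonic where positive, with $fg=0$. Choose $c$ so that $f-cg$ has mean zero on the sphere. Its Rayleigh quotient there is $d-1$, so $f-cg$ is linear.

Apply this to $(U_1,U_2)$, to $U_1$ and the distance function from the admissible half-space, or to $(U_i,(\xi\cdot y)^-)$. We obtain $U_j=(p_j\cdot y)^+$ for each phase present whenever $x\in\mathcal C$ or an upper slope exists.

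Suppose instead that $x\notin\mathcal C$ and that there is a lower slope, say in the direction $e_d$. Then $U_i$ is harmonic in $\{y_d>0\}$. Integrating by parts against $y_d$ on the hemisphere shows that $U_i=0$ on $\{y_d=0\}$. The argument above, applied on each side, gives $U_i=ay_d^++by_d^-$. If $b>0$, adding a small positive bump to $U_i$ lowers the energy. So $b=0$.

In all cases $U$ is planar. Moving the boundary of phase $j$ outwards with speed $\phi$ changes the energy at the rate $-m_j(x,p_j)\int\phi$. One may always retract a phase, advance it when $x\notin\mathcal C$, and move a common interface in either direction. Hence the $p_j$ satisfy (FB).

An upper slope is $\lambda p_i$ with $\lambda\ge1$, and a lower slope is $\lambda p_i$ with $0<\lambda\le1$. This gives (V1)–(V3). Flatness follows from uniform convergence and Lemma 4(c), which prevents the rescaled sets $\overline{\Omega_i}$ from accumulating in $\{p_i\cdot y<0\}$. ∎

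## 3. The Signorini problem

Write points of the upper half-space as $(y',t)$. A *Signorini solution* in a half-ball is a local minimizer of the Dirichlet integral under the constraint $h\ge0$ on $\{t=0\}$. It is harmonic, and $\min\{h,-\partial_th\}=0$ on $\{t=0\}$. We use two classical facts; see also [PSU, Chapter 9].

* **(S1)** [AC] $\|h\|_{C^{1,1/2}(B_{1/2}^+)}\le C\|h\|_{L^\infty(B_1^+)}$.
* **(S2)** [ACS] Almgren's frequency is monotone. Equivalently, the quadratic mean $H(r)$ of $h$ over $\partial B_r\cap\{t>0\}$ is log-convex in $\log r$. In particular $H(r/2)^2\le H(r)H(r/4)$.

The proof of (S2) uses only $h\,\partial_th=(y'\cdot\nabla'h)\,\partial_th=0$ on $\{t=0\}$. It therefore does not require $h(0)=0$, and it also applies to harmonic functions with zero Neumann data. In both cases the even extension of $|h|$ is subharmonic.

Let $D_\rho=(-\rho,\rho)^d$, $D_\rho^+=D_\rho\cap\{t>0\}$ and $D_\rho'=D_\rho\cap\{t=0\}$. Fix
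$$R=\frac1{2\sqrt d},\qquad P(y',t)=8R^{-2}\big(|y'|^2+d(2t-t^2)\big).$$
Then $\Delta P<0$, and $P\ge8R^{-2}(|y'|^2+t^2)$ for $0\le t\le1$.

**Lemma 6.** *Let $\nu\in[0,\infty]$. Let $f$ be smooth on $\overline{D_R^+}$, with $|f|\le2$ and $f=0$ near $\{t=0\}$. There is a harmonic function $S$ in $D_R^+$, with $|S|\le2$, that attains $f$ continuously on $\partial D_R\cap\{t>0\}$ and is $C^1$ up to $D_R'$. On $D_R'$ it satisfies*
$$S\ge0,\qquad\partial_tS\le\nu,\qquad S=0\text{ wherever }\partial_tS<\nu.$$
*Moreover $\|S\|_{C^{1,1/2}(D_{R/4}^+)}\le C(d)$, independently of $\nu$.*

*Proof.* For $\nu=\infty$, solve the Dirichlet problem and use odd reflection. Otherwise minimize $\int|\nabla S|^2+2\nu\int_{D_R'}S$ subject to $S\ge0$ on $D_R'$. Truncation gives $|S|\le2$, and $S-\nu t$ is a Signorini solution. So (S1) gives the estimate if $\nu\le\partial_tP(0)$.

Let $\nu>\partial_tP(0)$ and $z\in D_{R/2}'$. The function $S-P(\cdot-z)$ is subharmonic in $B_{R/2}^+(z)$ and nonpositive on the curved boundary. At a positive maximum on the flat part we would have $S>0$, hence a positive $t$-derivative, which is impossible. So $S(z)=0$, and odd reflection gives the estimate. ∎

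## 4. Improvement of flatness

We distinguish three cases for a ball $B_r(x)$ and an exponent $\gamma>0$.

* **Case C (contact):** $x\in\mathcal C$ and $\gamma<1/2$.
* **Case F (full contact):** $x\in\mathcal C$, $\Gamma_1\cap B_r(x)\subset\mathcal C$ and $\gamma<1$.
* **Case O (one phase):** $x\in\Gamma_i$, $B_r(x)\cap\mathcal C=\emptyset$ and $\gamma<1$.

**Proposition 7.** *In each case there are $\theta,\varepsilon_0\in(0,1)$, independent of $x$ and $r$, with the following property. If $\varepsilon\le\varepsilon_0$, $r^\sigma\le\varepsilon_0\varepsilon$ and $u$ is $\varepsilon$-flat in $B_r(x)$, then $u$ is $\theta^\gamma\varepsilon$-flat in $B_{\theta r}(x)$.*

*Proof.* The number $\theta$ is chosen in Step 4 in terms of structural constants. If no $\varepsilon_0$ works, there is a sequence of counterexamples $(x,r,\varepsilon,p)$, indexed by $k$, with $\varepsilon\to0$ and $r^\sigma=o(\varepsilon)$. We usually omit $k$, and we pass to subsequences freely. In Case O we call the relevant phase $1$ and ignore the other.

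**Step 1: normalization and interior limit.** Let $m=m_i(x,p_i)$ and $a_i=(Q_i(x)+m)^{1/2}\in[1,C]$. Choose $T=A(x)^{1/2}O$, with $O$ orthogonal, such that $T^\top p_i=s_ia_ie_d$. Set
$$v_i(y)=\frac{u_i(x+rTy)}{ra_i},\qquad c_i=\lim a_i^2,\qquad\mu=\lim\frac m{2\varepsilon}\in[0,\infty].$$
We keep the names $\Omega_i,\Gamma_i,\mathcal C$ for the rescaled sets. In Cases C and F of (W), the wall is still $\{y_d=0\}$. The rescaled matrix is $I+o(\varepsilon)$ and the rescaled weights are $Q_i(x)+o(\varepsilon)$.

We have $|v_i-s_iy_d|\le\varepsilon$ on $\overline{\Omega_i}\cap B_1$. The connected set $B_1\cap\{s_iy_d>\varepsilon\}$ misses $\Gamma_i$, and it meets $\Omega_i$ by Lemma 4(c). Hence, in $B_1$,
$$\{s_iy_d>\varepsilon\}\subset\Omega_i\subset\{s_iy_d>-\varepsilon\}.\tag{4}$$

The functions $w_i^k(y',t)=(v_i(y',s_it)-t)/\varepsilon$ are bounded by $1$ on $B_1\cap\{t>\varepsilon\}$. Let $w_i$ be a weak-$*$ limit. By Lemma 4(a), on compact subsets of $B_1^+$ the function $w_i^k$ differs by $o(1)$ from its averages over balls of any fixed small radius. Therefore $w_i^k\to w_i$ locally uniformly in $B_1^+$, and $w_i$ is harmonic.

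**Step 2: a touching principle.** Put $t_i^\pm(y)=\Phi_\pm(u_i(x+rTy))/(ra_i)$, so that $t_i^\pm=v_i(1+o(\varepsilon))$. Let $\rho\le R$. Let $\varphi$ be smooth near $\overline{D_\rho^+}$, with $\pm\Delta\varphi<0$. On $\overline{\Omega_i}\cap\overline{D_\rho}$ define
$$\Theta_i^\pm[\varphi](y)=\pm\Big(\frac{t_i^\pm(y)-s_iy_d}{\varepsilon}-\varphi\big(y',t_i^\pm(y)\big)\Big).$$

*Claim. Suppose this function attains its maximum at $y_k$, and $y_k\to\bar y\in D_\rho$. Then $\bar y_d=0$, and $y_k\in\Gamma_i$ for large $k$. At the corresponding point, $u_i$ has an upper slope (sign $+$) or a lower slope (sign $-$) for which*
$$m_i=m+2\varepsilon\big(c_i\partial_t\varphi(\bar y)+o(1)\big).\tag{5}$$

If $\bar y_d\ne0$, the strictly subharmonic function $\pm(w_i-\varphi)$ would have an interior maximum. So $\bar y_d=0$.

Let $M_k$ be the maximum value; these values are bounded. On a small fixed cube around $\bar y$, define $\psi$ implicitly by
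$$\psi-\varepsilon\varphi(y',\psi)=s_iy_d\pm\varepsilon M_k.$$
Then $\pm(t_i^\pm-\psi)\le0$ on $\overline{\Omega_i}$, with equality at $y_k$. Differentiating gives
$$\nabla\psi=\frac{s_ie_d+\varepsilon\nabla'\varphi}{1-\varepsilon\partial_t\varphi},\qquad D^2\psi=O(\varepsilon),\qquad\Delta\psi=\varepsilon\Delta\varphi+O(\varepsilon^2).$$

Suppose $y_k\in\Omega_i$, and let $E$ be the rescaled ellipsoid of Lemma 4(b) at $y_k$. By (4) it shrinks to $\bar y$, and its shape tends to that of a ball. Hence $\pm(\langle\psi\rangle_E-\psi(y_k))<0$. It follows that $\pm(\langle t_i^\pm\rangle_E-t_i^\pm(y_k))<0$, contradicting Lemma 4(b). Thus $y_k\in\Gamma_i$ and $\psi(y_k)=0$.

For the sign $+$, we have $t_i^+\le\psi^+$ in the small cube. For the sign $-$, note that $\psi\le0$ on $\Gamma_i$ and that $\psi$ increases in the direction $s_ie_d$. By (4), $\psi\le0$ outside $\Omega_i$, so $t_i^-\ge\psi^+$.

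Since $t_i^\pm=v_i+o(|y-y_k|)$, the vector $\nabla\psi(y_k)$ is an upper, respectively lower, slope of $v_i$. Formula (5) follows from $|\nabla\psi|^2=1+2\varepsilon\partial_t\varphi+O(\varepsilon^2)$. This proves the Claim.

As a first application, **in Case O we have $\mu\le C$**. Indeed, $\Theta_1^-[2-P]$ equals $2$ at the origin and is negative on $\partial D_R$, uniformly for large $k$. The Claim and (V2) give $\mu\le c_1\partial_tP(0)$.

**Step 3: comparison with the linearized problem.** Let $\chi(t)\in[0,1]$ be a smooth cutoff vanishing near $t=0$. We construct harmonic functions $h_i$ in $D_R^+$ with data $\chi w_i$ on $\partial D_R\cap\{t>0\}$.

* In Cases C and F of (TP), let $S=-(h_1+h_2)$ be given by Lemma 6 with $\nu=\mu(c_1^{-1}+c_2^{-1})$. Let $c_1h_1-c_2h_2$ have zero Neumann data on $D_R'$.
* In Cases C and F of (W), let $S=-h_1$ be given by Lemma 6 with $\nu=\mu/c_1$.
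* In Case O, impose $c_1\partial_th_1=-\mu$ on $D_R'$.

In all cases $\|h_i\|_{L^\infty}+\|h_i\|_{C^{1,1/2}(D_{R/4}^+)}\le C_1$, with $C_1$ independent of $\chi$ and of the sequence. On $D_R'$ the function $b=c_i\partial_th_i$ does not depend on $i$, and $\mu+b\ge0$. In Case O, $\mu+b\equiv0$. In the other cases, $S\ge0$ on $D_R'$ and $S=0$ wherever $\mu+b>0$.

Fix $\eta>0$ and put
$$\Pi=\eta\,(G+3-t-t^2),\qquad G=-\sum_{j<d}\sum_\pm\log\sqrt{(y_j\pm R)^2+t^2}.$$
In $D_R^+$ we have $G>0$, $\Pi\ge\eta(G+2)$ and $\Delta\Pi=-2\eta$. On $D_R'$ we have $\partial_t\Pi=-\eta$. The function $G$ blows up at the edge $\partial D_R\cap\{t=0\}$, so $\eta G\ge C_1+1$ in a neighbourhood $V$ of this edge. Choose $\chi$ equal to $1$ on $\partial D_R\cap\{t>0\}$ outside a smaller neighbourhood.

Let a superscript $\tau$ denote mollification at scale $\tau$ in the variables $y'$ only. The functions $h_i^\tau$ are harmonic with smooth traces. They are therefore smooth up to $\{t=0\}$, and we extend them smoothly across it. Choose $\rho<R$ close to $R$, and then $\tau$ small, so that:

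1. Each point of $\partial D_\rho\cap\{t\ge0\}$ either lies in $V$, or has $t>0$ and $|h_i^\tau-w_i|\le\eta$.
2. $|h_i^\tau-h_i|\le\eta$ on $D_\rho^+$.
3. The oscillation of $b$ is less than $\eta$ on flat discs of radius $2\tau$ centred in $D_\rho'$.

In Cases C and F, property 3 gives, for $\bar y\in D_\rho'$,
$$\mu+b^\tau(\bar y)\ge\eta\quad\Longrightarrow\quad S^\tau=0\text{ on }\{t=0\}\text{ near }\bar y.\tag{6}$$

Write $\Theta_i^\pm=\Theta_i^\pm[h_i^\tau\pm\Pi]$. We show that
$$\Theta_i^\pm\le0\quad\text{on }\overline{\Omega_i}\cap\overline{D_\rho}\quad\text{for large }k.\tag{7}$$
By property 1 and Step 1, $\limsup\Theta_i^\pm(y_k)\le-\eta$ whenever $y_k$ approaches $\partial D_\rho$. So the Claim applies to any sequence of positive maxima, and (5) reads
$$m_i=m+2\varepsilon\big(b^\tau(\bar y)\mp c_i\eta+o(1)\big).\tag{8}$$
This has two consequences.

* At a positive maximum of $\Theta_i^-$, the quantity (8) is positive. So $y_k\in\mathcal C$, by (V2).
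* At a positive maximum of $\Theta_i^+$, (V1) gives $\mu+b^\tau(\bar y)\ge\eta$.

In Case O both conclusions are impossible, so (7) holds.

In (W), at a maximum of the first kind $y_k$ lies on the wall, so $\Theta_1^-(y_k)=-S^\tau-\Pi<0$. At a maximum of the second kind, (6) gives $\Theta_1^+(y_k)=-(y_k)_d/\varepsilon-\Pi<0$. Both contradict positivity.

In (TP), by the symmetry between the phases, it suffices to exclude $M_k:=\max\{\max\Theta_1^-,\max\Theta_2^+\}>0$. For points $z=(y',z_d)\in\Gamma_1$ and $y=(y',y_d)\in\Gamma_2$ we have
$$\Theta_1^-(z)-\Theta_2^+(y)=\frac{z_d-y_d}{\varepsilon}-S^\tau(y',0).\tag{9}$$

Suppose $M_k=\Theta_2^+(y_k)$. Then $y_k\in\Gamma_2$, and $S^\tau(y_k',0)=0$ by (6). Since $y_k\notin\Omega_1$, (4) provides a point of $\Gamma_1$ vertically above $y_k$ or equal to it. By (9), $\Theta_1^-$ also attains the value $M_k$.

We may therefore assume $M_k=\Theta_1^-(y_k)$. Then $y_k\in\mathcal C$. By (9) with $z=y=y_k$, and since $S^\tau\ge0$ on $\{t=0\}$, the function $\Theta_2^+$ is also maximal at $y_k$. Now (V3) and (8) give $c_1\eta\le-c_2\eta$, which is absurd. This proves (7).

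Let $\eta\to0$. Along a subsequence, the corresponding functions $h_i$ converge in $C^1(\overline{D_{R/4}^+})$, and we keep the names $h_i,S,b$ for the limits. From (7),
$$v_i(y)=s_iy_d+\varepsilon h_i(y',v_i(y))+o(\varepsilon)\quad\text{uniformly on }\overline{\Omega_i}\cap D_{R/5}.\tag{10}$$
The $C^{1,1/2}$ bound persists. So do the conditions $c_i\partial_th_i=b\ge-\mu$ and $S\ge0$ on $\{t=0\}$, and $b=-\mu$ in Case O.

**Step 4: the new model.** Since $0\in\Gamma_i$, (10) gives $h_i(0)=0$.

In Case F every vertical line through $D_{R/5}'$ meets $\mathcal C$, so (10) gives $S=0$ on $D_{R/5}'$. In Cases F and O, reflection therefore gives $C^2$ bounds near the origin. Thus
$$|h_i(y)-\nabla h_i(0)\cdot y|\le C|y|^{1+\lambda},$$
where $\lambda=1/2$ in Case C and $\lambda=1$ otherwise. In every case $\lambda>\gamma$.

In Cases C and F, $S\ge0=S(0)$ on $\{t=0\}$. Hence $\nabla'h_2(0)=-\nabla'h_1(0)$ in (TP), and $\nabla'h_1(0)=0$ in (W). Set
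$$e=e_d+\varepsilon\nabla'h_1(0),\qquad m'=(m+2\varepsilon b(0))^+,\qquad a_i'=(Q_i(x)+m')^{1/2}.$$
Then $p_i'=s_ia_i'T^{-\top}e/|e|$ is a model at $x$. Since $\mu+b(0)\ge0$, we have $a_i'/a_i=1+\varepsilon b(0)/c_i+o(\varepsilon)$. Substituting in (10),
$$|u_i(y)-p_i'\cdot(y-x)|\le(C\theta^{1+\lambda}+o(1))\,\varepsilon r\quad\text{on }\overline{\Omega_i}\cap B_{\theta r}(x).$$
Here $C$ depends neither on $\theta$ nor on the sequence. If $\theta$ is small enough that $2C\theta^\lambda\le\theta^\gamma$, this contradicts the choice of the sequence. ∎

## 5. Proof of Theorem 1 except for the endpoint

Let $\gamma\le\sigma$. Then the condition $r^\sigma\le\varepsilon_0\varepsilon$ is preserved when $(r,\varepsilon)$ is replaced by $(\theta r,\theta^\gamma\varepsilon)$, so Proposition 7 can be iterated. By Lemma 4(c), consecutive models differ by at most $C\theta^{j\gamma}\varepsilon$. They converge to a model $p(x)$ with
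$$|p_i(x)-p_i|\le C\varepsilon,\qquad|u_i(y)-p_i(x)\cdot(y-x)|\le C\varepsilon r^{-\gamma}|y-x|^{1+\gamma}\ \text{ on }\overline{\Omega_i}\cap B_r(x).\tag{11}$$
Our aim is the expansion
$$|u_i(y)-p_i(x)\cdot(y-x)|\le M|y-x|^{1+\gamma}\qquad(y\in\overline{\Omega_i}\text{ near }x_*),\tag{$E_\gamma$}$$
with $M$ independent of $x\in\Gamma_i$.

Flatness can be recentred. Suppose $u$ is $\varepsilon$-flat in $B_{2\rho}(z)$, and let $x$ be a point with $|x-z|\le\rho$ whose phases all belong to the model at $z$. Subtract the flatness inequality at $x$, and adjust the lengths of the $p_i$ by $O(\rho^\sigma)$ so as to keep $m$ fixed. This shows that $u$ is $(4\varepsilon+C\rho^\sigma)$-flat in $B_\rho(x)$. We use this in two ways.

**(I)** By Lemma 5 and (11), $(E_\gamma)$ holds uniformly at those points $x$ near $x_*$ for which Case C, F or O holds in a ball of fixed radius.

**(II)** Suppose $(E_\gamma)$ holds at $z\in\mathcal C$ with constant $M$. Let $x\in\Gamma_i$, with $\rho=|x-z|$ small, and suppose Case F or O holds in $B_{c\rho}(x)$. Then $(E_\gamma)$ holds at $x$, with a constant controlled by $M$ and $c$.

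Indeed, $u$ is $M'\rho^\gamma$-flat in $B_{c\rho}(x)$, and we may take $M'\ge1/\varepsilon_0$. So (11) gives the expansion for $|y-x|<c\rho$, together with $|p_i(x)-p_i(z)|\le C\rho^\gamma$. For $|y-x|\ge c\rho$ the expansion follows from the one at $z$.

Now let $x_*\in\mathcal C$ and $\gamma<1/2$. Statement (I) gives $(E_\gamma)$ on $\mathcal C$. Statement (II), with $z$ a nearest contact point, gives it on $\Gamma_i\setminus\mathcal C$. If $x_*\notin\mathcal C$, statement (I) in Case O suffices, for any $\gamma\le\sigma$.

It remains to deduce the theorem from $(E_\gamma)$. Comparing two expansions on the ball given by Lemma 4(c) shows that $p_i\in C^{0,\gamma}(\Gamma_i)$. For $B_{2r}(y)\subset\Omega_i$ and any affine $\ell$,
$$\|\nabla(u_i-\ell)\|_{L^\infty(B_r(y))}+r^\gamma[\nabla u_i]_{C^{0,\gamma}(B_r(y))}\le C\big(r^{-1}\|u_i-\ell\|_{L^\infty(B_{2r}(y))}+r^\sigma\big).$$
This is Campanato's estimate. Property (H3) supplies its two inputs: Caccioppoli's inequality for $u_i-\ell$, and the bound $\int_{B_\rho}|\nabla(u_i-h)|^2\le C\rho^{d+2\sigma}$ for the replacement $h$ with frozen coefficients.

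Apply it with $2r=\delta(y)$ and with $\ell$ the expansion at a nearest point of $\Gamma_i$. Together with $(E_\gamma)$, it shows that $(u_i,\nabla u_i)$, extended by $(0,p_i)$ on $\Gamma_i$, satisfies Whitney's $C^{1,\gamma}$ conditions on $\overline{\Omega_i}$. Let $\tilde u_i$ be a $C^{1,\gamma}$ extension.

Since $\nabla\tilde u_i(x_*)\ne0$, the set $\{\tilde u_i>0\}$ is locally a $C^{1,\gamma}$ epigraph. It is connected, contains $\Omega_i$ and misses $\Gamma_i$, so it equals $\Omega_i$. Finally, (V1)–(V3) give (FB). ∎

**Remark.** In the wall theorem of [STV], (1) is assumed only for balls centred on $\Gamma_1$, and no PDE is imposed. Then (H3) holds for those balls, and the derivative in the proof of Lemma 4(a) is bounded by $C\min\{1,\delta^\sigma(\delta/r)^{d/2}\}$. So Lemma 4(a) holds with $\sigma'=2\sigma/(d+2)$.

The proof of $(E_{\sigma'})$ uses (H3) only through Lemma 4(a). Whitney's theorem on $\Gamma_1$ and (4) then show that $\Gamma_1$ is $C^{1,\sigma'}$ near the wall. Thus regularity at the wall holds in every dimension under that weaker hypothesis too.

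## 6. The endpoint $\gamma=1/2$

Let $\sigma>1/2$ and $x_*\in\mathcal C$. Fix
$$\kappa=\frac{\sigma-1/2}{d+2}\in(0,\tfrac18),\qquad\gamma=\frac12-\frac\kappa6>\frac13,$$
and apply Section 5 with this $\gamma$. In (W) put $g_2=0$.

The gap $g=g_1+g_2$ is nonnegative. By (FB), the value of $m_i$ at the point of $\Gamma_i$ over $x'$ is a continuous function $m(x')\ge0$, independent of $i$, and $gm=0$. Let $Z\subset\mathcal C$ be the set where $m=0$.

**Lemma 8.** *The expansion $(E_{1/2})$ holds uniformly at points $z\in Z$ near $x_*$.*

*Proof.* By an affine change of variables, assume $z=0$, $A(0)=I$ and $\nabla u_i(0)=s_i\sqrt{c_i}\,e_d$, where $c_i=Q_i(0)$. We take the graphs $g_i$ in these coordinates. Set
$$w_i(y',t)=c_i^{-1/2}\,\tilde u_i(y',s_it)-t.$$
Then $w_i\in C^{1,\gamma}$ vanishes at $0$ together with its gradient, and $|g_i(y')|\le C|y'|^{1+\gamma}$. On $\{t=g_i(y')\}$,
$$w_i=-g_i,\qquad2c_i\partial_tw_i=m+O(|y|^{2\gamma}+|y|^\sigma).\tag{12}$$
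In (TP) put $S=-(w_1+w_2)$ and $N=c_1w_1-c_2w_2$. In (W) put $S=-w_1$ and ignore $N$.

*Approximation.* We claim that for each small $r$ and each $F\in\{S,N\}$ there is a function $h$ with
$$\|F-h\|_{L^\infty(B_r^+)}\le Cr^{3/2+\kappa/6}.\tag{13}$$
Here $h$ is a Signorini solution if $F=S$, and is harmonic with zero Neumann data if $F=N$.

The functions $\hat w_i=w_i(r\,\cdot)/r^{1+\gamma}$ are bounded in $C^{1,\gamma}(B_2)$, and the rescaled free boundaries lie in $\{|t|\le Cr^\gamma\}$. Let $\tau=r^\kappa$, which is much larger than $r^\gamma$. With a standard mollifier $\phi_\tau$, set
$$\bar w_i(y)=(\hat w_i*\phi_\tau)(y+2\tau e_d).$$
Then $\|\bar w_i-\hat w_i\|_{C^1(B_1)}\le C\tau^{1/3}$. For $y\in B_1^+$ the mollifier is supported inside the phase, so (H3) gives
$$|\Delta\bar w_i|\le Cr^{\sigma-\gamma}\tau^{-1-d/2}\le C\tau.$$
Form $\bar S$ and $\bar N$ from the $\bar w_i$, and let $\eta=C\tau^{1/3}$ with $C$ large. Using (12) and $\min\{g,m\}=0$, we get
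$$|\Delta\bar S|,\ |\Delta\bar N|\le\eta\ \text{ in }B_1^+,\qquad|\min\{\bar S,-\partial_t\bar S\}|,\ |\partial_t\bar N|\le\eta\ \text{ on }\{t=0\}.$$

The function $\bar S+\eta(3-t-t^2)$ is superharmonic. On $\{t=0\}$ it is nonnegative and has nonpositive $t$-derivative. The function $\bar S-\eta(3-t-t^2)$ is subharmonic. On $\{t=0\}$ it has nonnegative $t$-derivative wherever it is positive.

By the weak comparison principle, the Signorini solution with data $\bar S+\eta$ on the hemisphere lies between these two functions. The same barriers work for $\bar N$. Scaling back gives the error $Cr^{1+\gamma+\kappa/3}=Cr^{3/2+\kappa/6}$, which proves (13).

*Three spheres.* Fix a small $r_0$ and let $r_j=2^{-j}r_0$. Let $n_j$ be $r_j^{-3/2}$ times the quadratic mean of $F$ on $\partial B_{r_j}\cap\{t>0\}$. Put $L_j=\log(1+n_j)$.

For nonnegative numbers, $b^2\le ac$ implies $(1+b)^2\le(1+a)(1+c)$. Also, $\log(1+\cdot)$ is 1-Lipschitz on $[0,\infty)$. So (S2) and (13), with $r=2r_j$, give
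$$L_{j+2}-2L_{j+1}+L_j\ge-C2^{-j\kappa/6}.$$
Summing, we obtain
$$L_{l+1}-L_l\ge L_{j+1}-L_j-C'2^{-j\kappa/6}\qquad(l\ge j).\tag{14}$$

By Section 5, $|w_i|\le C_{\gamma',z}|y|^{1+\gamma'}$ on $\{t\ge g_i\}$ for every $\gamma'<1/2$. Between $\{t=0\}$ and $\{t=g_i\}$, the function $w_i$ varies by at most $C|y|^{1+2\gamma}\le C|y|^{3/2}$. So the same bound holds on $\{t\ge0\}$, and consequently $L_l/l\to0$.

The right side of (14) therefore cannot be positive for any $j$. This means $L_{j+1}-L_j\le C'2^{-j\kappa/6}$, and hence $\sup_jn_j\le C$. The constants $C_{\gamma',z}$ do not enter this bound, so it is uniform in $z$.

Using (13) again, with the subharmonicity of $|h|$, we get $|F|\le C|y|^{3/2}$ on $\{t\ge0\}$. Hence $|w_i|\le C|y|^{3/2}$ on $\{t\ge0\}$, and then on $\{t\ge g_i\}$. ∎

We can now finish the proof of Theorem 1. If $x_*\notin Z$, then $m>0$ and $g=0$ near $x_*$. Statement (I) in Case F gives $(E_{1/2})$.

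Suppose $x_*\in Z$. Let $x\in\Gamma_i\setminus Z$, let $z$ be a nearest point of $Z$, and put $\rho=|x-z|$. Since the graphs are Lipschitz, for small $c$ the disc $\{|y'-x'|<c\rho\}$ contains no common zero of $g$ and $m$.

This disc is therefore covered by the disjoint open sets $\{g>0\}$ and $\{m>0\}$. Being connected, it lies in one of them. So Case O or Case F holds in $B_{c\rho}(x)$, and both allow the exponent $1/2$. Lemma 8 and (II) give $(E_{1/2})$ at $x$.

The last part of Section 5 now applies with exponent $1/2$. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

For a ball $B$, let $B^*=B$ in (TP) and $B^*=B\cap\{x_d>0\}$ in (W).

### The characterization

One implication in (b) is Theorem 1. For the other, suppose $u$ satisfies the conclusion of Theorem 1 with exponent $\gamma$.

Given $m\ge0$ and vectors with $|p_i|^2=Q_i+m$, define
$$\mathcal E(v)=\sum_i\int_{B\cap\{v_i>0\}}|\nabla v_i-p_i|^2+m\,|B^*\cap\{v=0\}|.$$
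Expanding the squares gives $\mathcal E(v)=J(v,B)-2\sum_i\int_Bp_i\cdot\nabla v_i+m|B^*|$. The middle term depends only on boundary values. So every competitor $v$ satisfies
$$J(u,B)-J(v,B)\le\mathcal E(u).\tag{15}$$

*Balls near the free boundary.* Let $B$ have radius $r$ and centre on some $\Gamma_i$. If $B\cap\mathcal C=\emptyset$, take $m=0$ and, for each phase meeting $B$, let $p_j$ be the gradient at a point of $\Gamma_j\cap B$. Otherwise take the gradients at a point of $B\cap\mathcal C$.

In the second case the gap is at most $Cr^{1+\gamma}$ over $B$. If it is not identically zero there, then $m\le Cr^\gamma$ by (FB). In both cases $\mathcal E(u)\le Cr^{d+2\gamma}$. Enlarging the ball extends this to all balls within distance $Kr$ of the free boundary, for any fixed $K$.

*Other balls.* In a remaining ball, either $u=0$, and there is nothing to prove, or $u_i\ge cKr$ for some $i$. Let $h$ be the harmonic replacement of $u$. For large $K$, Poincaré's inequality gives
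$$J(v,B)-J(h,B)\ge\int_B|\nabla(v-h)|^2-Q_i\,|B\cap\{v_i=0\}|\ge0.$$
Hence
$$J(u,B)-J(v,B)\le\int_B|\nabla(u-h)|^2.\tag{16}$$
The right side is at most $\min_p\int_B|\nabla u-p|^2\le Cr^{d+2\gamma}$. This proves (b).

### Optimality when $\sigma<1/2$

Suppose $\sigma=\alpha/2$. By Whitney's theorem there is a $C^{1,\sigma}$ function that vanishes on $\{x_d=|x_1|^{1+\sigma}\}$ and whose gradient there is the upward unit normal. Let $u_1$ be its positive part near $0$, and in (TP) let $u_2(x)=u_1(x',-x_d)$. By (b), this is an $\alpha$-almost-minimizer with $A=I$ and $Q_i=1$.

Suppose $\sigma=\beta$. By (15), $x_d$ and $x_d^+$ are minimizers for $A=I$ and $Q_i=1$. Compose them with the volume-preserving map $x\mapsto(x',x_d-|x_1|^{1+\beta})$. This gives exact minimizers for a $C^{0,\beta}$ matrix, with free boundary $\{x_d=|x_1|^{1+\beta}\}$.

### Optimality when $\sigma\ge1/2$

We use conformal parametrizations, in the spirit of [CS, DSV2]. The examples depend only on $(x_1,x_d)$. They have $A=I$, $Q_i=Q(x_1)$ and, in (TP), $u_2(x)=u_1(x',-x_d)$.

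For $\zeta=\xi+\mathrm i\eta$ in a small closed upper half-disc, define $x_1+\mathrm ix_d=\int_0^\zeta e^H$. We make three choices.

1. $H=\mathrm i\sqrt\zeta$, $u_1=\eta$ and $Q=1$.
2. $H=-\mathrm i\sqrt\zeta\,(\log\zeta-\mathrm i\pi)$, $u_1=\eta$ and $Q=e^{2\pi\sqrt{\xi^+}}$. Here $\xi=\xi(x_1)$ is the boundary parameter, so $Q\in C^{0,1/2}$.
3. $H$ as in Example 2, $u_1=\eta\,e^{-\pi\operatorname{Re}\sqrt\zeta}$ and $Q=1$.

On the negative axis, $H$ is real and negative. On the positive axis, $H=\mathrm i\sqrt\xi$ in Example 1, and $H=-\pi\sqrt\xi+\mathrm i\sqrt\xi\log(1/\xi)$ in the other two.

It follows that (FB) holds and that $\Omega_1=\{x_d>g(x_1)\}$, with $g=0$ for $x_1\le0$. As $x_1\downarrow0$, we have $g'\sim\sqrt{x_1}$ in Example 1 and $g'\sim\sqrt{x_1}\log(1/x_1)$ in the other two. It remains to show that, near $0$, Examples 1 and 2 are minimizers and Example 3 is a 1-almost-minimizer.

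In each example $u_1\in C^1(\overline{\Omega_1})$, $\partial_du_1\ge c$ and $|D^2u_1|\le Cu_1^{-3/4}$. We calibrate with the field of vertical translates. Write
$$\nabla u_1=Y(x_1,u_1),\qquad\Delta u_1=f(x_1,u_1),$$
so that $\partial_1Y_1+Y\cdot\partial_tY=f$. Here $f=0$ in Examples 1 and 2, and $|f|\le Ct^{-1/2}$ in Example 3. Define
$$\ell(x_1,t)=\frac1{Y_d}\int_0^tf,\qquad X(x_1,t)=2\int_0^t(Y-\ell e_d),\qquad m(x_1)=|Y(x_1,0)|^2-Q(x_1).$$
The component $X_1$ is $C^1$, and $X_d$ is $C^1$ in $t$. For small $v\ge0$ in $H^1$, evaluating the fields at $(x_1,v)$, we have almost everywhere
$$|\nabla v|^2+Q\mathbf 1_{\{v>0\}}-\operatorname{div}[X(x_1,v)]=\big(|\nabla v-Y|^2+2\ell(\partial_dv-Y_d)-m\big)\mathbf 1_{\{v>0\}}.$$
The bracket is at least $-\ell^2-m$, and it equals $-m$ when $v=u_1$.

Truncate a competitor so that $|v|\le\sup_B|u|$. Apply the identity to $v_1$ and its reflected version to $v_2$. Since $m\ge0$, and $m=0$ wherever $g>0$, integration gives
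$$J(u,B)-J(v,B)\le|B|\,\sup\{\ell(x_1,t)^2:\ t\le\textstyle\sup_B|u|\}.$$
In Examples 1 and 2 the right side is zero.

In Example 3 we have $\ell^2\le Ct$, so the right side is at most $Cr^{d+1}$ for balls within distance $Kr$ of the free boundary. In the remaining balls $|\Delta u|\le Cr^{-1/2}$, and (16) gives the same bound. This proves (a). ∎

## 8. Proof of Corollary 3

By [DSV, Corollary 1.3], $\partial\Omega_i$ is locally a $C^{1,\eta}$ graph outside a closed singular set. This set is empty for $d\le4$, and it meets neither $\partial\mathcal D$ nor the other boundaries.

Let $x_*$ be a regular point. By this $C^1$ regularity, it lies on the boundary of at most two of the disjoint sets $\Omega_1,\dots,\Omega_n,\mathbb R^d\setminus\overline{\mathcal D}$. Each optimal cell is connected, so it is the positivity set of its normalized first eigenfunction $u_i$. By Schauder estimates, these eigenfunctions are Lipschitz near $x_*$.

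Take $u=u_i-u_j$ if two cells meet at $x_*$, and $u=u_i$ otherwise. The weights in $J$ are the corresponding $q_i,q_j$.

We check (H2) as in [STV]. Let $v$ be an admissible Lipschitz competitor in a small ball $B_r(x)$ centred on the free boundary, with $J(v,B_r(x))\le J(u,B_r(x))$. The positivity sets of its phases are admissible in (2). Since $|u|\le Cr$ in the ball, $\int v_i^2\ge1-Cr^{d+2}$. Hence
$$\lambda_1(\{v_i>0\})\le\int|\nabla v_i|^2+Cr^{d+2}.$$
Optimality now gives (H2) with $\omega(r)=Cr^2$.

If $x_*\in\partial\mathcal D$, flatten the boundary by a $C^{1,\beta}$ shear. This produces problem (W) with a $C^{0,\beta}$ matrix. In all cases the eigenvalue equation gives (H3) with some $\sigma>1/2$. At a regular one-phase point, the blow-up is a half-plane solution. The proof of Theorem 1 therefore applies with $\gamma=1/2$. ∎

The examples of Section 7 concern the functional $J$. I do not claim that $1/2$ is optimal for problem (2) itself.

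## References

* [A] J. Andersson, *Optimal regularity for the Signorini problem and its free boundary*, arXiv:1310.2511.
* [AC] I. Athanasopoulos, L. Caffarelli, *Optimal regularity of lower dimensional obstacle problems*, Zap. Nauchn. Sem. POMI 310 (2004).
* [ACS] I. Athanasopoulos, L. Caffarelli, S. Salsa, *The structure of the free boundary for lower dimensional obstacle problems*, Amer. J. Math. 130 (2008).
* [CS] H. Chang-Lara, O. Savin, *Boundary regularity for the free boundary in the one-phase problem*, Contemp. Math. 723 (2019).
* [DEST] G. David, M. Engelstein, M. Smit Vega Garcia, T. Toro, *Regularity for almost-minimizers of variable coefficient Bernoulli-type functionals*, arXiv:1909.05043.
* [DET] G. David, M. Engelstein, T. Toro, *Free boundary regularity for almost-minimizers*, arXiv:1702.06580.
* [DS] D. De Silva, *Free boundary regularity for a problem with right hand side*, Interfaces Free Bound. 13 (2011).
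* [DSS] D. De Silva, O. Savin, *Almost minimizers of the one-phase free boundary problem*, arXiv:1901.02007.
* [DSV] G. De Philippis, L. Spolaor, B. Velichkov, *Regularity of the free boundary for the two-phase Bernoulli problem*, Invent. Math. 225 (2021), arXiv:1911.02165.
* [DSV2] G. De Philippis, L. Spolaor, B. Velichkov, *(Quasi-)conformal methods in two-dimensional free boundary problems* (2021).
* [FSV] L. Ferreri, L. Spolaor, B. Velichkov, *Fine structure of the two-phase Bernoulli free boundaries in 2D*, arXiv:2604.23843.
* [FV] L. Ferreri, B. Velichkov, *A one-sided two phase Bernoulli free boundary problem*, arXiv:2309.01749.
* [JS] D. Jerison, O. Savin, *Some remarks on stability of cones for the one-phase free boundary problem*, Geom. Funct. Anal. 25 (2015).
* [OAI] OpenAI, *The critical dimension for one-phase Bernoulli minimizers*, preprint (2026).
* [PSU] A. Petrosyan, H. Shahgholian, N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, AMS (2012).
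* [STV] L. Spolaor, B. Trey, B. Velichkov, *Free boundary regularity for a multiphase shape optimization problem*, arXiv:1810.06963.
* [W] G. S. Weiss, *Partial regularity for a minimum problem with free boundary*, J. Geom. Anal. 9 (1999).
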